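# Cone multipliers near $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bochner–Riesz multiplier of critical order $(d-1)/2$ for the truncated light cone in $\mathbb R^{d+1}$ is of weak type $(1,1)$ for every $d\ge 2$. The same holds for every smooth cone, with no curvature hypothesis. The untruncated multipliers map $H^1$ to $L^{1,\infty}$.

## 1. Introduction

Let $d\ge2$, put $n=d-1$, and let $\rho$ be a smooth real function on $\mathbb R^d\setminus\{0\}$, homogeneous of degree one. We study Fourier multipliers on $\mathbb R^{d+1}$ which are singular on the cone $\tau=\rho(\xi)$,
$$m(\xi,\tau)=b(\xi,\tau)\,g(\tau-\rho(\xi)),\qquad b\in C_c^\infty\big((\mathbb R^d\setminus\{0\})\times\mathbb R\big).\tag{1.1}$$
Our only hypothesis concerns the strength of the singularity.

**Order Assumption.** *The function $g$ is smooth on $\mathbb R\setminus\{0\}$ and $|g^{(k)}(s)|\le C_k|s|^{n/2-k}$ for all $k\ge0$.*

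The model case, up to a smooth term, is the truncated cone multiplier
$$\big(1-|\xi|^2/\tau^2\big)_+^{\delta}\,\psi(\tau),\qquad \psi\in C_c^\infty(0,\infty),\tag{1.2}$$
with $\delta=(d-1)/2$. For larger $\delta$ its kernel is integrable.

For the sphere in place of the cone, the weak type $(1,1)$ bound at the critical order was proved by Christ [2]. Christ and Sogge [4] removed the curvature hypothesis. Their results apply to a cone in $\mathbb R^{d+1}$ only at the larger order $d/2$. The sharp $L^p$ estimates for (1.2) due to Wolff [18], Bourgain and Demeter [1], and Guth, Wang and Zhang [7] lose an $\varepsilon$ in the order and do not reach the endpoint.

Endpoint results for (1.2) are known in high dimensions. Heo, Hong and Yang [8] obtained the weak type $(1,1)$ bound for $d\ge4$. Heo, Nazarov and Seeger [9], [10] proved weak type $(p,p)$ bounds for $d\ge 4$ and $1<p<2(d-1)/(d+1)$. For estimates on $H^p$ with $p<1$ see [11]. The restriction $d\geq 4$ has a simple source. The relevant scalar products decay like $(\text{distance})^{-(d-1)/2}$, and they have to be summed over one-dimensional sets. As far as we know, the weak type $(1,1)$ problem has remained open for $d=2$ and $d=3$, and for cones with degenerate cross section in all dimensions.

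**Theorem 1.1.** *For every $d\ge2$ the operator $T=m(D)$ is of weak type $(1,1)$.*

There is a companion result for multipliers invariant under dyadic dilations.

**Theorem 1.2.** *The operator with multiplier $\sum_{w\in\mathbb Z}m(2^w\xi,2^w\tau)$ maps $H^1(\mathbb R^{d+1})$ to $L^{1,\infty}(\mathbb R^{d+1})$.*

### 1.3 Remarks and examples

**1.3.1.** Theorem 1.1 shows that (1.2) is of weak type $(1,1)$ on $\mathbb R^3$ for $\delta=1/2$, and on $\mathbb R^4$ for $\delta=1$. The order cannot be lowered. The kernel of (1.2) has size $|t|^{-\delta-(d+1)/2}$ on a fixed portion of the unit neighborhood of the light cone, so it is not in $L^{1,\infty}$ when $\delta<(d-1)/2$.

**1.3.2.** After a rotation, every smooth conic hypersurface is locally of the form $\tau=\rho(\xi)$. Its principal curvatures may vanish to any order on any set. The choice $g(s)=|s|^{n/2+i\gamma}$ is allowed.

**1.3.3.** The full cone multiplier $(1-|\xi|^2/\tau^2)_+^{(d-1)/2}$ is the sum of a Mikhlin multiplier, a multiplier as in Theorem 1.2, and the reflection of the latter. It therefore maps $H^1$ to $L^{1,\infty}$. We do not address its behavior on $L^1$.

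**1.3.4.** No decoupling, square function or local smoothing estimate is used. We also make no claim about the endpoint problem for $p>1$.

The proof rests on the stopping time argument by *length* and *thickness* of Seeger, Tao and Wright [15]. That argument has a precursor in [2] and a relative in the density decomposition of [9]. The part of $f$ with small length is thrown into an exceptional set, and the part with small thickness is estimated in $L^2$. In [15] the $L^2$ estimate loses a logarithm. For cones that estimate is not available, because thickness does not prevent concentration along light rays. We replace it by a dual statement with no loss (Proposition 3.3), which bounds the length of the level sets of a dyadic piece of $T^*h$.

Length and thickness are defined in §2, and kernel estimates are collected in §3. The stopping time argument in §4 reduces Theorem 1.1 to Proposition 3.3. In §5 we show that sets of dimension at most $5/4$ produce few tangencies. This gives Proposition 3.3 in §6. Theorem 1.2 is proved in §7.

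Several other ideas are borrowed. The sector decomposition and the exceptional sets are those of [14], and the treatment of degenerate directions follows Tao [17]. Random grids are used as in [13]. Counting tangencies in this context goes back to Wolff [18]. Our count combines an entropy form of the path argument of Christ [3] (compare the Heisenberg group inequality in [6]) with repeated rescaling in the space of points and slopes, a device also used in [5].

## 2. Length and thickness

Let $l(Q)$ be the sidelength of a cube $Q\subset\mathbb R^{d+1}$. For $j\ge1$ put $L_j=2^{\lfloor(1-\frac1{8d})j\rfloor}$, and let $\mathcal Q_j$ be the family of half-open dyadic cubes with $1\le l(Q)\le L_j$.

The *length* $\Lambda_j[S]$ of a bounded set $S$ is the minimum of $\sum l(Q)$ over all covers of $S$ by cubes in $\mathcal Q_j$. The *thickness* of a function $f$ is
$$\Theta_j[f]=\sup_{Q\in\mathcal Q_j}\frac1{l(Q)}\int_Q|f|.$$
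Apart from the upper bound on the sidelengths, these are the quantities of [15]. They satisfy
$$\int_S|f|\le\Lambda_j[S]\,\Theta_j[f].\tag{2.1}$$
We also need a discrete form of Frostman's lemma.

**Lemma 2.1.** *Every bounded set $S$ contains a finite set $X$ with $\#X\ge\Lambda_j[S]$, which has at most one point in each dyadic unit cube and satisfies*
$$\#(X\cap B)\lesssim l(B)^{5/4}\quad\text{for all cubes $B$ with }1\le l(B)\le2^j.\tag{2.2}$$

**Proof.** Let $X\subset S$ be maximal subject to $\#(X\cap Q)\le l(Q)$ for all $Q\in\mathcal Q_j$. Every point of $S$ lies in a cube for which equality holds. The maximal such cubes are disjoint and cover $S$, so $\Lambda_j[S]\le\#X$.

If $l(B)\le L_j$ then $\#(X\cap B)\lesssim l(B)$. If $L_j<l(B)\le2^j$ then $\#(X\cap B)\lesssim l(B)(l(B)/L_j)^d\lesssim l(B)^{9/8}$. ∎

## 3. Preliminary reductions

Constants may depend on $d,\rho,b$ and the $C_k$. By a partition of unity and rotations we may assume that $b(\xi,\tau)=0$ unless $\xi$ lies in a compact set $\mathcal A\subset\{\xi_d>0\}$. We write $z=(y,t)$ for points of $\mathbb R^d\times\mathbb R$, and $x=(x',x_d)$ for vectors in $\mathbb R^d$. Put
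$$\omega=\xi'/\xi_d,\qquad\varphi(\omega)=\rho(\omega,1),\qquad v_\theta=\nabla\rho(\theta,1).$$
By Euler's identity,
$$v_\theta'=\nabla\varphi(\theta),\qquad v_\theta\cdot(\omega,1)=\varphi(\theta)+\nabla\varphi(\theta)\cdot(\omega-\theta).\tag{3.1}$$

Fix $\beta\in C_c^\infty(\{\xi_d>0\})$ with $0\le\beta\le1$ and $\beta=1$ on $\mathcal A$. Fix a real $\chi\in C_c^\infty(\mathbb R^n)$ with $\sum_{k\in\mathbb Z^n}\chi(\cdot-k)^2=1$. For $\lambda\ge1$ and $\theta\in\lambda^{-1/2}\mathbb Z^n$ let
$$\chi^\lambda_\theta(\xi)=\beta(\xi)\chi(\lambda^{1/2}(\omega-\theta)),\qquad \|x\|_{\theta,\lambda}=|x\cdot(\theta,1)|+\lambda^{-1/2}|x'|.$$
We consider only the $O(\lambda^{n/2})$ indices with $\chi_\theta^\lambda\ne0$. The sum $\sum_\theta(\chi_\theta^\lambda)^2$ is at most $1$, and equals $1$ on $\mathcal A$. The unit ball of $\|\cdot\|_{\theta,\lambda}$ has measure $\approx\lambda^{n/2}$.

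In the linear coordinates $\xi=r(\theta,1)+(\lambda^{-1/2}\zeta,0)$, the function $\chi_\theta^\lambda$ is a bump function with bounded derivatives. On its support $\lambda(\rho(\xi)-v_\theta\cdot\xi)$ also has bounded derivatives. Hence, for $|t|\lesssim\lambda$ and every $k$, the kernel of $\chi_\theta^\lambda(D)e^{it\rho(D)}$ is bounded by a constant times
$$\lambda^{-n/2}\big(1+\|x+tv_\theta\|_{\theta,\lambda}\big)^{-k}.\tag{3.2}$$
For arbitrary $t$ its $L^1$ norm is $O((1+|t|/\lambda)^{d+1})$. Both bounds persist if the symbol is multiplied by a function with bounded derivatives in $(r,\zeta)$, such as $\chi_{\theta'}^{\lambda'}$ with $\lambda'\le\lambda$.

From (3.1) we also get, uniformly in $\lambda'\le\lambda$,
$$\|x+t(v_{\theta'}-v_\theta)\|_{\theta,\lambda}\lesssim1+\|x\|_{\theta',\lambda'}\qquad\text{if }|\theta-\theta'|\lesssim\lambda'^{-1/2},\ |t|\le\lambda'.\tag{3.3}$$

A dyadic partition of unity in $\tau-\rho(\xi)$ gives $m=m_0+\sum_{j\ge1}m_j$. Here $m_0\in C_c^\infty(\mathbb R^{d+1}\setminus\{0\})$, and $m_j$ is supported where $2^{-j-1}\le|\tau-\rho(\xi)|\le2^{-j+1}$. Since $|m_j|\lesssim2^{-jn/2}$,
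$$\sum_{w\in\mathbb Z}\sum_{j\ge1}2^{jn}|m_j(2^w\xi,2^w\tau)|^2\lesssim1.\tag{3.4}$$
Let $T_j=m_j(D)$, with kernel $K_j$, and define the union of planks
$$\Pi_j=\bigcup_\theta\big\{(y,t):2^{-j}|t|+\|y+tv_\theta\|_{\theta,2^j}\le1\big\}.$$
It is contained in a ball of radius $O(2^j)$ about the origin.

**Lemma 3.1.** *Let $R=2^j$ and $A\ge1$.*

*(i) The kernel of $\chi_\theta^Rm_j$ has $L^1$ norm $O(R^{-n/2})$. Moreover $\|K_j\|_1\lesssim1$ and $\int_{(A\Pi_j)^c}|K_j|\lesssim A^{-1}$.*

*(ii) If $1\le l(Q)\le R$ then $|Q+A\Pi_j|\lesssim A^{d+1}l(Q)R^d$.*

*(iii) If $f$ is supported in $Q$ and $1\le l(Q)=2^\sigma\le R$, then $\|T_jf\|_1\lesssim2^{-\sigma/(2d+2)}|Q|\,\|f\|_\infty$.*

**Proof.** In the coordinates $r$, $\zeta$, $R(\tau-v_\theta\cdot\xi)$, the function $R^{n/2}\chi_\theta^Rm_j$ is a bump function. The same is true with $(\chi_\theta^R)^2$ in place of $\chi_\theta^R$. The corresponding kernels are therefore
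$$O\big(R^{-d}(1+|t|/R+\|y+tv_\theta\|_{\theta,R})^{-k}\big),$$
and (i) follows by summing in $\theta$.

For (ii) let $\ell=l(Q)$. Group the $\theta$ into $O((R/\ell)^{n/2})$ sets of diameter $O((\ell/R)^{1/2})$, and pick $\tilde\theta$ in one group. By (3.1), on the $A$-dilates of the planks of this group the vector $x=y+tv_{\tilde\theta}$ satisfies
$$|x\cdot(\tilde\theta,1)|\lesssim A\ell,\qquad |x'|\lesssim A(\ell R)^{1/2},\qquad |t|\le AR.$$
Adding $Q$ only translates this box and changes the constants. Summing the volumes gives (ii).

For (iii), apply the Cauchy–Schwarz inequality in $t$ and Plancherel's theorem to get
$$\|T_jf\|_2^2\lesssim R^{-d}\int\sup_\tau|\hat f(\xi,\tau)|^2\,d\xi\lesssim R^{-d}2^\sigma\|f\|_2^2.$$
Using Cauchy–Schwarz on $Q+A\Pi_j$ and (i) on its complement, we obtain
$$\|T_jf\|_1\lesssim\big(A^{(d+1)/2}2^{-\sigma n/2}+A^{-1}\big)|Q|\,\|f\|_\infty.$$
Take $A=2^{\sigma/(2d+2)}$. ∎

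Directions of small curvature contribute little to the kernel. Let $\psi_0\in C_c^\infty(-2,2)$ with $0\le\psi_0\le1$ and $\psi_0=1$ on $[-1,1]$.

**Lemma 3.2.** *If $N\ge1$ and $R=2^j\ge N^6$, then the kernel of $m_j\,\psi_0(N\det\varphi''(\omega))$ has $L^1$ norm $O(N^{-1/(2n)})$.*

**Proof.** Put $W=N^{1/(2n)}$, and decompose the $\omega$ variable smoothly into cubes of side $WR^{-1/2}$. Consider a cube that meets the support of the cutoff. At some point of it $\varphi''$ has an eigenvalue of size $O(W^{-2})$; let $e$ be a corresponding unit eigenvector. Since $W^3\le R^{1/2}$, we have $|\varphi''e|\lesssim W^{-2}$ on the whole cube.

Split the cube smoothly into $O(W^{n-1})$ boxes, of length $WR^{-1/2}$ in the direction $e$ and $R^{-1/2}$ in the orthogonal directions. Let $\theta$ be the center of a box, and rescale the box to unit size. Then
$$R\big(\varphi(\omega)-\varphi(\theta)-\nabla\varphi(\theta)\cdot(\omega-\theta)\big)$$
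has bounded derivatives. For second derivatives this follows from the choice of $e$, and for higher ones from $W^3\le R^{1/2}$. The cutoff also has bounded derivatives, because $NW\le R^{1/2}$.

As in Lemma 3.1, each box thus contributes $O(R^{-n/2})$ to the $L^1$ norm. There are $O(R^{n/2}/W)$ boxes. ∎

The following is the main estimate. It is proved in §6, and it applies equally to $T_j^*$, whose multiplier has the same form.

**Proposition 3.3.** *There is a constant $a\ge1$ such that for $j\ge1$, $0<\gamma\le1$ and $h\in L^2$ with $\|h\|_\infty\le1$,*
$$\Lambda_j\big[\{|T_jh|>\gamma\}\big]\lesssim\gamma^{-a}\,2^{-j}\|T_jh\|_2^2.$$

The level set is bounded, since $\widehat{T_jh}\in L^1$.

## 4. A stopping time argument

We prove a statement that covers both theorems. Let $T_j^w$ have multiplier $m_j(2^w\,\cdot)$. For $q\in\mathbb Z$ let $\mathcal M_qf=\sum_Q\|f\|_{L^\infty(Q)}\mathbf 1_Q$, the sum running over the dyadic cubes of side $2^q$.

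**Proposition 4.1.** *There is $c>0$ such that for every integer $\sigma\ge0$, every finite family of functions $f_w$, and every $\alpha>0$,*
$$\Big|\Big\{\Big|\sum_w\sum_{j>\sigma}T_j^wf_w\Big|>\alpha\Big\}\Big|\lesssim\frac{2^{-c\sigma}}\alpha\sum_w\|\mathcal M_{w+\sigma}f_w\|_1.$$

**Proof.** We may assume that the right side is finite, so that $f_w\in L^1\cap L^2$. The construction is made separately for each $w$. We describe it for $w=0$; the other cases follow by dilation. Write $f=f_0$ and $F=\mathcal M_\sigma f$.

*Selection of cubes.* Start with an integer $\kappa\ge\sigma$ such that $\alpha2^{\kappa d}>\|F\|_1$, and let $\kappa$ decrease to $\sigma$. At stage $\kappa$, let $\Omega$ be the union of the cubes selected so far. Select the family $\mathcal S_\kappa$ of maximal dyadic cubes with
$$2^\sigma\le l(Q)\le2^\kappa,\qquad\int_{Q\setminus\Omega}F>\alpha2^{\sigma+\kappa d}\,l(Q).$$
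Let $f^\kappa$ and $F^\kappa$ be the restrictions of $f$ and $F$ to $\bigcup_{\mathcal S_\kappa}Q\setminus\Omega$. Let $f^{\sigma-1}$ and $F^{\sigma-1}$ be what remains after the last stage. By construction,
$$\sum_{Q\in\mathcal S_\kappa}l(Q)\le\alpha^{-1}2^{-\sigma-\kappa d}\|F^\kappa\|_1.\tag{4.1}$$

Suppose that $i>\kappa$ and $2^\sigma\le l(Q)\le2^i$. Since $F^\kappa$ survived stage $i$, we have $\int_QF^\kappa\le\alpha2^{\sigma+id}l(Q)$. This bound extends to cubes with $l(Q)<2^\sigma$, because $F^\kappa$ is constant on dyadic cubes of side $2^\sigma$. For $j=\kappa+s\ge1$ with $s\ge1$, take $2^i=\max\{2^{\kappa+1},L_j\}$. Since $s\le j+1$, we obtain
$$\Theta_j[f^\kappa]\lesssim\alpha\,2^{\sigma+jd-s/8}.\tag{4.2}$$

*The scales $j\le\kappa$.* Put $A_{\kappa,j}=2^{(\kappa-j)/2+\sigma/(2d+2)}$ and
$$E=\bigcup_{\kappa}\ \bigcup_{Q\in\mathcal S_\kappa}\ \bigcup_{\sigma<j\le\kappa}\big(Q+A_{\kappa,j}\Pi_j\big).$$
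Fix $Q\in\mathcal S_\kappa$. By Lemma 3.1 (ii) and the inequality $d>(d+1)/2$, the sets with $2^j\ge l(Q)$ have total measure $O(2^{\sigma/2}l(Q)2^{\kappa d})$. The sets with $2^j<l(Q)$ all lie in one ball of radius $O(2^{\sigma/(2d+2)}(l(Q)2^\kappa)^{1/2})$, whose measure obeys the same bound. Thus (4.1) and Lemma 3.1 (i) give
$$|E|\lesssim2^{-\sigma/2}\alpha^{-1}\|F\|_1,\qquad\sum_\kappa\sum_{\sigma<j\le\kappa}\|T_jf^\kappa\|_{L^1(E^c)}\lesssim2^{-\sigma/(2d+2)}\|F\|_1.\tag{4.3}$$

*The scales $\kappa<j\le\kappa+16\sigma$.* Apply Lemma 3.1 (iii) on each dyadic cube of side $2^\sigma$. These terms, with $j>\sigma$, have total $L^1$ norm
$$O\big(\sigma2^{-\sigma/(2d+2)}\|F\|_1\big).\tag{4.4}$$

*The scales $j=\kappa+s$ with $s>16\sigma$.* Let $h\in L^2$ with $\|h\|_\infty\le1$. Put $\gamma=2^{-s/(32a)}$ and $S=\{|T_j^*h|>\gamma\}$. Since $\|T_j^*h\|_\infty\lesssim1$, we get from (2.1), (4.2) and Proposition 3.3 that
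$$\begin{aligned}|\langle T_jf^\kappa,h\rangle|&\lesssim\gamma\|f^\kappa\|_1+\Lambda_j[S]\,\Theta_j[f^\kappa]\\&\lesssim2^{-s/(32a)}\|F^\kappa\|_1+\alpha\,2^{-s/32}\,2^{jn}\|T_j^*h\|_2^2.\end{aligned}\tag{4.5}$$

*Conclusion.* Let $u=\sum_w\sum_{j>\sigma}T_j^wf_w$, which belongs to $L^2$. Let $C_0$ be a large constant, and let $G$ be the part of $\{|u|>C_0\alpha\}$ outside the sets $E$ constructed for all $w$. Take $h=\mathbf 1_G\,u/|u|$.

The estimates (4.3)–(4.5) are invariant under dilation. Sum them over $w$, $\kappa$ and $s$, using (3.4) and $\|h\|_2^2=|G|$. This yields
$$C_0\alpha|G|\le\langle u,h\rangle\le C2^{-c\sigma}\sum_w\|\mathcal M_{w+\sigma}f_w\|_1+C\alpha|G|,$$
with $C$ independent of $C_0$. Choose $C_0=2C$, add the measures of the sets $E$, and rescale $\alpha$. ∎

**Proof of Theorem 1.1.** Let $P$ be convolution with a Schwartz function whose Fourier transform equals $1$ on the support of $b$. For $f\in L^1\cap L^2$ we have
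$$Tf=m_0(D)f+\sum_{j\ge1}T_jPf.$$
The first operator is bounded on $L^1$. Since $\|\mathcal M_0Pf\|_1\lesssim\|f\|_1$, the sum is controlled by Proposition 4.1 with $\sigma=0$. ∎

## 5. Counting tangencies

Fix a large $\lambda$ and a small $\eta>0$. To a point $z=(y,t)$ and a direction $\theta$ we attach the plate
$$P_\theta(z)=\{x\in\mathbb R^d:\|x-y-tv_\theta\|_{\theta,\lambda}\le\lambda^\eta\}.$$

**Proposition 5.1.** *There is $\eta=\eta(d)\in(0,1/200]$ with the following property. Let $Y\subset\mathbb R^d\times[0,\lambda]$ satisfy $\#Y\lesssim\lambda^{5/4}$. Let $Z_\theta$ be the union of the sets $P_\theta(z)\cap P_\theta(\tilde z)$ over all $z,\tilde z\in Y$ with $|t-\tilde t|\ge\lambda^{1-2\eta}$. Then*
$$\sum_{\theta:\ |\det\varphi''(\theta)|\ge\lambda^{-2\eta}}|Z_\theta|\lesssim\lambda^{n-1/100}\,\#Y.$$

The trivial bound is $\lambda^{n+d\eta}\#Y$. We obtain the gain by applying the next lemma at many scales. Here $\mathbb H$ denotes Shannon entropy, $1/\varepsilon$ is a large integer, and $[x]=\varepsilon\lfloor x/\varepsilon\rfloor$ coordinatewise.

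**Lemma 5.2.** *Let $A,\tilde A$ be bounded symmetric matrices with $\|(\tilde A-A)^{-1}\|\le1/\mu$, where $0<\mu\le1$. Let $(\xi,F,G)$ be a random triple taking finitely many values, where $\xi\in[0,1)^n$ and $F,G$ are $C^2$ functions on $[0,1]^n$ with bounded gradients. Suppose that*
$$F''=A+O(\varepsilon),\quad G''=\tilde A+O(\varepsilon),\quad|F(\xi)-G(\xi)|+|\nabla F(\xi)-\nabla G(\xi)|=O(\varepsilon).$$
*Put $\mathcal D=2n\log\frac1\varepsilon-\mathbb H([\xi]\mid F)-\mathbb H([\xi]\mid G)$ and $\mathcal T=([\xi],[F(\xi)],[\nabla F(\xi)])$. Then*
$$\mathbb H(\mathcal T)\ge(2n+1)\log\tfrac1\varepsilon-3\mathcal D-(n+1)\log\tfrac1\mu-\log\log\tfrac1\varepsilon-O(1).$$

**Proof.** Form a Markov chain $W_i=(\xi_i,F_i,G_i)$, $0\le i\le3$, of copies of the triple. We draw $W_1$ conditionally on $F_1=F_0$, then $W_2$ conditionally on $G_2=G_1$, and then $W_3$ conditionally on $F_3=F_2$. Let $\Xi=([\xi_1],[\xi_2],[\xi_3])$. Each of the two conditional entropies in $\mathcal D$ is at most $n\log\frac1\varepsilon$. Hence the chain rule gives
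$$\mathbb H(\Xi\mid W_0)\ge2\,\mathbb H([\xi]\mid F)+\mathbb H([\xi]\mid G)\ge3n\log\tfrac1\varepsilon-2\mathcal D.\tag{5.1}$$

Let $B=\tilde A-A$. Up to an error $O(\varepsilon)$ in $C^1$, the function $G_i-F_i$ equals $\frac12B(x-\xi_i)\cdot(x-\xi_i)$. Subtract the identities for $i=1$ and $i=2$, and put $v=[\xi_2]-[\xi_1]$. We get
$$\begin{aligned}\nabla(F_3-F_0)(\xi_3)&=Bv+O(\varepsilon),\\(F_3-F_0)(\xi_3)&=Bv\cdot(\xi_3-\xi_1)-\tfrac12Bv\cdot v+O(\varepsilon).\end{aligned}$$

Suppose that $W_0$ and the copy $\mathcal T_3$ of $\mathcal T$ are known. Then $[\xi_3]$ is known, and both left sides are known up to $O(\varepsilon)$. The first equation leaves $O(\mu^{-n})$ possibilities for $v$. Once $v\neq0$ is known, the second equation confines $\xi_1$ to a slab of width $O(\varepsilon/(\mu|v|))$. In all cases there are $O(\mu^{-1}\varepsilon^{1-n}/(|v|+\varepsilon))$ possibilities for $[\xi_1]$. Therefore
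$$\mathbb H(\Xi\mid W_0,\mathcal T_3)\le(n-1)\log\tfrac1\varepsilon+\mathbb E\log\tfrac1{|v|+\varepsilon}+(n+1)\log\tfrac1\mu+O(1).\tag{5.2}$$

To bound the expectation, encode $v$ by first giving the dyadic size of $|v|+\varepsilon$. This shows
$$n\log\tfrac1\varepsilon-\mathcal D\le\mathbb H([\xi_2]\mid W_1)\le\mathbb H(v)\le n\,\mathbb E\log\tfrac{|v|+\varepsilon}\varepsilon+\log\log\tfrac1\varepsilon+O(1).$$
So the expectation in (5.2) is at most $\mathcal D+\log\log\frac1\varepsilon+O(1)$. Finally, $\mathbb H(\mathcal T_3)$ is at least the difference of the left sides of (5.1) and (5.2). ∎

**Proof of Proposition 5.1.** Call $(\theta,z,\tilde z)$ a *tangency* if the plates $P_\theta(z)$ and $P_\theta(\tilde z)$ meet, $|t-\tilde t|\ge\lambda^{1-2\eta}$, and $|\det\varphi''(\theta)|\ge\lambda^{-2\eta}$. Let $\mathcal R$ be a maximal set of tangencies in which each of the pairs $(\theta,z)$ and $(\theta,\tilde z)$ determines the triple.

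By maximality, $Z_\theta$ is covered by the plates of the triples in $\mathcal R$ with direction $\theta$. The sum to be estimated is therefore $O(\lambda^{n/2+d\eta}\#\mathcal R)$. We may assume $\mathcal R\ne\emptyset$, and we put
$$\Delta=\log\big(\lambda^{n/2}\#Y/\#\mathcal R\big).$$
If $d\eta\le1/200$, it suffices to show that $\Delta\ge\frac1{64}\log\lambda$ for large $\lambda$.

Let $\Phi_z(\omega)=\lambda^{-1}(y\cdot(\omega,1)+t\varphi(\omega))$. By (3.1), every tangency satisfies
$$|\Phi_z-\Phi_{\tilde z}|(\theta)\le2\lambda^{\eta-1},\qquad|\nabla\Phi_z-\nabla\Phi_{\tilde z}|(\theta)\le2\lambda^{\eta-1/2}.\tag{5.3}$$
Let $J$ be a large integer, assume $\eta\le1/(2J)$, and put $K=\lfloor\lambda^{1/(2J)}\rfloor$. The terms $O(\cdot)$ below may depend on $J$.

There is a subset of $\mathcal R$, of relative size $\gtrsim K^{-4}$, on which each of $t/\lambda$ and $\tilde t/\lambda$ lies in a fixed interval of length $K^{-2}$. Choose $(\theta,z,\tilde z)$ uniformly from this subset.

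Let $\theta_i=K^{-i}\lfloor K^i\theta\rfloor$. For $0\le i<J$ define the nonnegative numbers
$$e_i=2n\log K-\mathbb H(\theta_{i+1}\mid\theta_i,z)-\mathbb H(\theta_{i+1}\mid\theta_i,\tilde z).$$
Since $(\theta,z)$ determines the triple,
$$\mathbb H(\theta\mid z)\ge\tfrac n2\log\lambda-\Delta-4\log K-O(1),$$
and the same holds for $\tilde z$. Also $\mathbb H(\theta_0)$ and $\mathbb H(\theta\mid\theta_J)$ are $O(1)$. The chain rule now gives
$$\sum_ie_i\le2\Delta+8\log K+O(1).\tag{5.4}$$

Next define
$$\mathcal P_j=\big(\theta_i,\ \lfloor K^{2i}\Phi_z(\theta_i)\rfloor,\ \lfloor K^i\nabla\Phi_z(\theta_i)\rfloor\big)_{i\le j}.$$
This is a function of $(z,\theta_j)$. For $j\le J-3$ it takes $O(1)$ values given $(\tilde z,\theta_j)$, by (5.3) and Taylor's formula.

Fix $2\le j\le J-3$ and condition on $\mathcal P_j$. Let $\ell$ be the affine function whose value and gradient at $\theta_j$ are the rounded value and gradient of $\Phi_z$ recorded in $\mathcal P_j$. Put $\varepsilon=K^{-2}$ and
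$$\xi=K^j(\theta-\theta_j),\qquad F(x)=K^{2j}(\Phi_z-\ell)(\theta_j+K^{-j}x),$$
and define $G$ in the same way from $\Phi_{\tilde z}$.

We check the hypotheses of Lemma 5.2. Take $A=\lambda^{-1}t\varphi''(\theta)$ and $\tilde A=\lambda^{-1}\tilde t\varphi''(\theta)$, evaluated at one triple in the conditional support. The Hessians of $F$ and $G$ differ from these by $O(\varepsilon)$, since $j\ge2$, and we may take $\mu\approx\lambda^{-4\eta}$. The contact condition follows from (5.3), since $j\le J-3$ and $\lambda^\eta\lesssim K$.

Knowing $[\xi]$ is the same as knowing $\theta_{j+2}$. By the two properties of $\mathcal P_j$ noted above, the average of $\mathcal D$ is at most $e_j+e_{j+1}+O(1)$. Hence
$$\mathbb H(\mathcal T\mid\mathcal P_j)\ge(4n+2)\log K-3(e_j+e_{j+1})-4(n+1)\eta\log\lambda-O(\log\log\lambda).$$

Given $\mathcal P_{j+1}$, each of $[\xi]$ and $[\nabla F(\xi)]$ takes $O(K^n)$ values. Once $[\xi]$ is also known, Taylor's formula at $\theta_{j+1}$ determines $F(\xi)$ up to $O(K^{-2})$. Thus $\mathbb H(\mathcal T\mid\mathcal P_{j+1})\le2n\log K+O(1)$, and consequently
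$$\mathbb H(\mathcal P_{j+1}\mid\mathcal P_j)\ge(2n+2)\log K-3(e_j+e_{j+1})-4(n+1)\eta\log\lambda-O(\log\log\lambda).$$

Sum over $j$, and use (5.4) and $\mathbb H(\mathcal P_{J-2})\le\log\#\mathcal R$. With $C_n$ depending only on $n$, we find
$$\log\#\mathcal R\ge(n+1)\log\lambda-12\Delta-C_n(J^{-1}+J\eta)\log\lambda-O(\log\log\lambda).$$
On the other hand, the bound on $\#Y$ gives
$$\log\#\mathcal R\le\big(\tfrac n2+\tfrac54\big)\log\lambda-\Delta+O(1).$$
Choose $J$, and then $\eta$, so that $C_n(J^{-1}+J\eta)\le\frac1{16}$. Since $n\ge1$, we obtain $11\Delta\ge\frac3{16}\log\lambda-O(\log\log\lambda)$, which is enough. ∎

## 6. The main estimate

We first prove a Bessel type inequality for solutions of the half-wave equation. From now on $\eta$ is the constant of Proposition 5.1.

**Proposition 6.1.** *Let $N$ be sufficiently large, $R\ge N^{1/\eta}$, and $u(\cdot,t)=e^{it\rho(D)}u_0$. Suppose that $u_0\in L^2$, that $\hat u_0$ is supported in $\mathcal A\cap\{|\det\varphi''(\omega)|\ge1/N\}$, and that*
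$$\|\chi_\nu^R(D)u_0\|_\infty\le R^{-n/2}\quad\text{for all }\nu.\tag{6.1}$$
*Let $X\subset\mathbb R^d\times[0,R)$ be finite, with $\#(X\cap B)\lesssim l(B)^{5/4}$ for all cubes with $1\le l(B)\le R$. Then*
$$\sum_{z\in X}|u(z)|\lesssim N^{-1}\#X+N^{1/\eta}(\#X)^{1/2}\|u_0\|_2.$$

**Proof.** Write $u_\theta^\lambda=\chi_\theta^\lambda(D)u$. For $\lambda\le R$, this is a sum of $O((R/\lambda)^{n/2})$ terms $\chi_\theta^\lambda(\chi_\nu^R)^2(D)u$. So (3.2) and (6.1) give
$$|u_\theta^\lambda(x,t)|\lesssim\lambda^{-n/2},\qquad|u(x,t)|\lesssim1,\qquad\text{for }|t|\le2R.\tag{6.2}$$

Let $M$ be a large integer depending on $\eta$. Put $\lambda_i=M^iN^{1/\eta}$ for $0\le i\le I$, where $\lambda_I\le R<M\lambda_I$. At scale $\lambda=\lambda_i$ we use only those $\theta$ with $u_\theta^\lambda\ne0$. They satisfy $|\det\varphi''(\theta)|\ge\lambda^{-2\eta}$.

*Choice of grids.* Let $\mathcal G_i$ be the standard grid of cubes of side $\lambda_i$, translated by a vector chosen uniformly in $[0,\lambda_I)^{d+1}$. We use the same vector for all $i$, so the grids are nested. Call $z$ bad if, for some $i$, it lies within $\lambda_i^{1-\eta}$ of the boundary of its cube in $\mathcal G_i$. This has probability $O(\sum_i\lambda_i^{-\eta})=O(1/N)$.

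Fix a translation for which $X$ has $O(\#X/N)$ bad points. By (6.2) we may discard them. Split the remaining points into $O(\lambda_0^{5/4})$ sets, each with at most one point in every cube of $\mathcal G_0$. By Cauchy–Schwarz it suffices to prove, for one such set, again called $X$, that
$$\sum_{z\in X}|u(z)|\lesssim N^{-1}\#X+(\#X)^{1/2}\|u_0\|_2.\tag{6.3}$$

*The energies.* For $B\in\mathcal G_i$ let $t_B$ be the lowest time in $B$. For $Y\subset B$ define
$$V_\theta^B(Y)=\bigcup_{(y,t)\in Y}P_\theta(y,t-t_B),\qquad\mathcal E^B(Y)=\sum_\theta\int_{V_\theta^B(Y)}|u_\theta^{\lambda_i}(x,t_B)|^2dx,$$
with the plates taken at scale $\lambda_i$. Put $\mathcal E_i=\sum_{B\in\mathcal G_i}\mathcal E^B(X\cap B)$. We claim that
$$\sum_{z\in X}|u(z)|\lesssim(\#X)^{1/2}\mathcal E_0^{1/2}+N^{-1}\#X,\tag{6.4}$$
$$\mathcal E_{i-1}^{1/2}\le\mathcal E_i^{1/2}+C\lambda_i^{-1/200}(\#X)^{1/2},\qquad 1\le i\le I,\tag{6.5}$$
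$$\mathcal E_I\lesssim\|u_0\|_2^2.\tag{6.6}$$
These imply (6.3), since $\sum_i\lambda_i^{-1/200}\lesssim1/N$. It is essential that the coefficient of $\mathcal E_i^{1/2}$ in (6.5) is exactly one.

*Proof of (6.4).* For $z=(y,t)\in X\cap B$ with $B\in\mathcal G_0$, write
$$u(z)=\sum_\theta\big[\chi_\theta^{\lambda_0}(D)e^{i(t-t_B)\rho(D)}u_\theta^{\lambda_0}(\cdot,t_B)\big](y).$$
The squared $L^2$ norms of the kernels have sum $O(1)$. So the integrals over the plates $P_\theta(y,t-t_B)$ contribute $O(\mathcal E^B(\{z\})^{1/2})$. By (3.2) and (6.2), the rest contributes $O(\lambda_0^{-\eta})=O(1/N)$. Each cube contains at most one point of $X$, and (6.4) follows.

*Proof of (6.6).* The cubes of $\mathcal G_I$ that meet $X$ lie in $O(M)$ horizontal layers. The set $V_\theta^B(X\cap B)$ lies within $O(\lambda_I)$ of the spatial projection of $B$. These sets thus have bounded overlap in each layer, and (6.6) follows from Plancherel's theorem.

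*Proof of (6.5).* Let $\lambda=\lambda_i$ and $\lambda'=\lambda_{i-1}$. Let $B'\in\mathcal G_{i-1}$ be contained in $B\in\mathcal G_i$, and put $Y=X\cap B'$. We first show that
$$\mathcal E^{B'}(Y)^{1/2}\le\mathcal E^B(Y)^{1/2}+C\lambda^{-1}(\#Y)^{1/2}.\tag{6.7}$$
The map
$$(g_\theta)_\theta\longmapsto\Big(\chi_{\theta'}^{\lambda'}(D)\,e^{i(t_{B'}-t_B)\rho(D)}\sum_\theta\chi_\theta^\lambda(D)g_\theta\Big)_{\theta'}$$
is a contraction on $\ell^2(L^2)$. It sends $(u_\theta^\lambda(\cdot,t_B))$ to $(u_{\theta'}^{\lambda'}(\cdot,t_{B'}))$. Split each $u_\theta^\lambda(\cdot,t_B)$ into its parts inside and outside $V_\theta^B(Y)$. The image of the inside parts has norm at most $\mathcal E^B(Y)^{1/2}$.

For the outside parts only pairs with $|\theta-\theta'|\lesssim\lambda'^{-1/2}$ occur. Let $x\in V_{\theta'}^{B'}(Y)$, say
$$x=y+(t-t_{B'})v_{\theta'}+x_0,\qquad(y,t)\in Y,\quad\|x_0\|_{\theta',\lambda'}\le\lambda'^{\,\eta}.$$
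By (3.2), the kernel that produces the value at $x$ is centered at
$$x+(t_{B'}-t_B)v_\theta=y+(t-t_B)v_\theta+\big[x_0+(t-t_{B'})(v_{\theta'}-v_\theta)\big].$$
By (3.3), the bracket has norm $\|\cdot\|_{\theta,\lambda}$ at most $C_1\lambda'^{\,\eta}$, with $C_1\ge1$ independent of $M$. We choose $M$ so that $M^\eta\ge2C_1$. The center is then at distance at least $\lambda^\eta/2$, in this norm, from the complement of $V_\theta^B(Y)$.

By (3.2) and (6.2), the image of the outside parts is therefore $O(\lambda^{-k})$ on $V_{\theta'}^{B'}(Y)$, for every $k$. Since $\sum_{\theta'}|V_{\theta'}^{B'}(Y)|\lesssim\lambda^{n+d\eta}\#Y$, this proves (6.7).

Now we add the $M^{d+1}$ subcubes of $B$. Points $z,\tilde z\in X$ in different subcubes satisfy $|z-\tilde z|\ge\lambda'^{\,1-\eta}$, because they are not bad. If their plates in some direction meet, then $|z-\tilde z|\lesssim|t-\tilde t|+\lambda^{1/2+\eta}$. For large $N$ it follows that $|t-\tilde t|\ge\lambda^{1-2\eta}$.

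Thus the sets $V_\theta^B(X\cap B')$ can overlap only inside the set $Z_\theta$ of Proposition 5.1, formed from $X\cap B-(0,t_B)$. That proposition and (6.2) give
$$\sum_{B'\subset B}\mathcal E^B(X\cap B')\le\mathcal E^B(X\cap B)+C\lambda^{-1/100}\#(X\cap B).$$
Combining this with (6.7) and Minkowski's inequality, we obtain (6.5). ∎

**Proof of Proposition 3.3.** Let $R=2^j$, and let $X$ be the set given by Lemma 2.1 for $S=\{|T_jh|>\gamma\}$. It suffices to bound $\#X$. Put $N=(C_2/\gamma)^{2n}$, with $C_2$ large.

The function $T_jh$ has Fourier support in a fixed ball, so
$$\gamma^2\#X\le\sum_{z\in X}|T_jh(z)|^2\lesssim\|T_jh\|_2^2.$$
This proves the assertion when $R<N^{1/\eta}$.

Suppose that $R\ge N^{1/\eta}$. Let $U$ be obtained from $T_jh$ by applying the multiplier $1-\psi_0(N\det\varphi''(\omega))$. By Lemma 3.2 we have $|U|\ge\gamma/2$ on $X$, and clearly $\|U\|_2\le\|T_jh\|_2$. The cutoff is smooth at scale $R^{-1/2}$, so the proof of Lemma 3.1 (i) gives
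$$\|\chi_\nu^R(D)U\|_\infty\lesssim R^{-n/2}.$$

Take a Schwartz function $\phi$ on $\mathbb R$ with $\hat\phi=1$ on $[-2,2]$. Since $\hat U$ is supported where $|\tau-\rho(\xi)|\le2/R$,
$$U(\cdot,t)=\int R^{-1}\phi\Big(\frac{t-t'}R\Big)\,e^{i(t-t')\rho(D)}U(\cdot,t')\,dt'.$$

Let $X_k$ be the part of $X$ with $kR\le t<(k+1)R$. For fixed $t'$, consider the wave $e^{i(t-t')\rho(D)}U(\cdot,t')$ with the time origin moved to $kR$. After division by $C(1+|t'/R-k|)^{d+1}$, it satisfies the hypotheses of Proposition 6.1. Apply that proposition and integrate in $t'$, using the rapid decay of $\phi$. We get
$$\sum_{z\in X_k}|U(z)|\lesssim\frac{\#X_k}N+N^{1/\eta}(\#X_k)^{1/2}\Big(\int\frac{\|U(\cdot,t')\|_2^2}{(1+|t'/R-k|)^2}\,\frac{dt'}R\Big)^{1/2}.$$
Summing in $k$ by Cauchy–Schwarz gives
$$\gamma\,\#X\lesssim N^{-1}\#X+N^{1/\eta}(\#X)^{1/2}R^{-1/2}\|T_jh\|_2.$$
For large $C_2$ the first term on the right can be absorbed. The proposition follows with $a=2+4n/\eta$, and this completes the proof of Theorem 1.1. ∎

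## 7. Estimates for the untruncated multipliers

We now prove Theorem 1.2. The multiplier $\sum_wm_0(2^w\,\cdot)$ satisfies Mikhlin's condition, so it maps $H^1$ to $L^1$. It remains to treat $\sum_w\sum_{j\ge1}T_j^w$.

Every $f\in H^1\cap L^2$ has an atomic decomposition that converges in $L^2$ (see [16, Ch. III]). It therefore suffices to consider a finite sum $f=\sum_ic_ia_i$ and finitely many $w$, with bounds independent of their number. Here $a_i$ has mean zero, is supported in a cube of side $2^{q_i}$, and satisfies $|a_i|\le2^{-q_i(d+1)}$. We divide the terms $c_iT_j^wa_i$ into three groups.

*The terms with $w\ge q_i$.* Let $P_w$ be the dilate of $P$ for which $T_j^w=T_j^wP_w$. The cancellation of $a_i$ gives
$$\|\mathcal M_wP_wa_i\|_1\lesssim2^{q_i-w}.$$
Apply Proposition 4.1 with $\sigma=0$ and $f_w=\sum_{q_i\le w}c_iP_wa_i$. It bounds the $L^{1,\infty}$ quasinorm of this group by $C\sum|c_i|$.

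*The terms with $w=q_i-\sigma$ and $j>\sigma\ge1$.* For fixed $\sigma$ put $f_w=\sum_{q_i=w+\sigma}c_ia_i$. Then $\sum_w\|\mathcal M_{w+\sigma}f_w\|_1\lesssim\sum|c_i|$. Apply Proposition 4.1 at the height $c'2^{-c\sigma/2}\alpha$, with $c'$ chosen so that these heights add up to $\alpha$. Summing in $\sigma$, we see that this group exceeds $\alpha$ in absolute value on a set of measure $O(\alpha^{-1}\sum|c_i|)$.

*The terms with $w=q_i-\sigma$ and $1\le j\le\sigma$.* These can be estimated in $L^1$, one atom at a time. By translation and dyadic dilation we may assume that $q_i=0$ and that $a_i$ is supported near the origin.

For fixed $j$, all derivatives of the multiplier $\sum_{\sigma\ge j}m_j(2^{-\sigma}\,\cdot)$ are $O(2^{-jn/2})$. Indeed, the summands have boundedly overlapping supports, and each derivative costs a factor $O(2^{j-\sigma})$. The same holds for any partial sum. By Cauchy–Schwarz and Plancherel's theorem,
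$$\Big\|\sum_{\sigma\ge j}T_j^{-\sigma}a_i\Big\|_1\lesssim\Big\|(1+|z|)^{d+1}\sum_{\sigma\ge j}T_j^{-\sigma}a_i\Big\|_2\lesssim2^{-jn/2}.$$
This is summable in $j$, and Theorem 1.2 follows. ∎
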